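\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\done}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cp}{{\mathfrak p}}
\newcommand{\cq}{{\mathfrak q}}
\newcommand{\cm}{{\mathfrak m}}
\newcommand{\sub}{\subseteq}
\newcommand{\wb}{\overline}
\newcommand{\ph}{\varphi}
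\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\cw}{cw}

\begin{document}
\begin{center}
{\Large\bf Finitely generated soluble groups of derived\\[2mm]
length four have finite commutator width}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The commutator width of a group is the least number of commutators which
suffices to express every element of its derived subgroup. Rhemtulla showed
in 1969 that it is finite for finitely generated soluble groups of derived
length three. For derived length four, the problem has been open even for the
free soluble group on two generators. We settle this case, with a bound
depending only on the number of generators. More generally, every finitely
generated abelian-by-nilpotent-by-metabelian group has finite commutator width.
The main tool is a shift-invariant generation theorem for Koszul relations in
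infinitely many variables.
\end{abstract}
{\bf Classification:} primary 20F12; secondary 20F16, 20J05, 13E15\\[2mm]
{\bf Key words:} soluble group, commutator width, verbal width, relation module,
Koszul relation, valuation, convolutional code, Schur multiplier

\section{Introduction and statement of results}

The \emph{commutator width} $\cw(\Gamma)$ of a group $\Gamma$ is the least $w$
such that each element of $\Gamma'$ is a product of $w$ commutators; it is
$\infty$ if no such $w$ exists. A long-standing question asks whether
$\cw(\Gamma)<\infty$ for every finitely generated soluble group $\Gamma$
(see \cite[Problem 4.34]{Kou} and \cite[Question 21]{Nik}).

The answer is known to be affirmative for finitely generated
abelian-by-nilpotent groups (Stroud \cite{Str}), for polycyclic groups
(Roman'kov \cite{Rom}) and for soluble minimax groups (Segal \cite{Se2}).
In these classes, every word has finite width. Segal \cite{Se1} also bounded the
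commutator width of a finite soluble group in terms of its number of generators.
With no further finiteness hypothesis, Rhemtulla \cite{Rhe} gave an affirmative
answer up to derived length three. Nikolov \cite{Nik} singles out the free
soluble group of rank two and derived length four as an open case.
Our main result covers all groups of this derived length.

\begin{thm}\label{thmA}
For each $d\in\N$ there is $w(d)\in\N$ such that $\cw(\Gamma)\leq w(d)$ for every
$d$-generator soluble group $\Gamma$ of derived length at most four.
\end{thm}

This is the case $c=2$ of the next theorem, in which $\gamma_c$ denotes the
$c$th term of the lower central series.

\begin{thm}\label{thmB}
For each $d\in\N$ there is $w_0(d)\in\N$ with the following property.
If $\Gamma$ is a $d$-generator group and $\gamma_c(\Gamma'')$ is abelian for
some $c\geq 2$, then
\[
\cw(\Gamma)\leq w_0(d)+(c-1)d.
\]
In particular, finitely generated abelian-by-nilpotent-by-metabelian groups
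have finite commutator width.
\end{thm}

The Schur multiplier of a finitely generated soluble group need not be
finitely generated, as $\Z\wr\Z$ shows. Nevertheless, we have:

\begin{cor}\label{corC}
Let $\Gamma$ be a $d$-generator soluble group of derived length at most three.
Then every class in $H_2(\Gamma,\Z)$ is represented by a closed, connected,
oriented surface of genus $w(d)$.
\end{cor}

\begin{rem}
The general question remains open from derived length five onwards;
see Remark~\ref{limits}.
\end{rem}

The proof reduces to a group $G$ in which $G'''$ is central. Its elements are
then sums of values of the commutator pairing on $M=G''/G'''$. If $M$ were a
finitely generated module, boundedly many summands would do. As this fails in
general, we combine two arguments.

First, the equation which expresses an element of $G'''$ as a product of
commutators with the generators of $G$ is quadratic over $M$, and can be solved
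by successive approximation. This point of view is familiar from finite groups
\cite{Se1,NS}, where the approximation terminates. In our situation it need not.
We arrange, however, that the error lies in arbitrarily high powers of one
\emph{finitely generated} ideal of $\Z[G'/G'']$ (Proposition~\ref{approx}).
Second, a high power of such an ideal moves any given finite subset of $M$,
modulo $2M$, into a submodule with a bounded number of generators
(Proposition~\ref{generation}). This disposes of the error.

The second statement resembles the theorems of Forster \cite{For} and Swan
\cite{Swa} on numbers of generators. Their bounds involve the Krull dimension,
which is infinite here. We use the translation action of $G/G'$ to compensate.

\section{Notation, conventions and basic facts}\label{secbasic}

We write $\N:=\{1,2,\ldots\}$, $a^b:=b^{-1}ab$ and $[a,b]:=a^{-1}a^b$. Thus
\begin{equation}\label{commid}
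[ab,c]=[a,c]^b[b,c]\quad\mbox{and}\quad [a,bc]=[a,c][a,b]^c.
\end{equation}
Modules over groups are right modules. The involution of a group ring which
inverts the group elements is denoted by $\alpha\mapsto\wb{\alpha}$.

\begin{numba}\label{rhem}
\emph{Every finitely generated soluble group of derived length at most three
has finite commutator width} \cite{Rhe}. We let $w_3(d)$ be the commutator width
of the free soluble group of rank $d$ and derived length three.
\end{numba}

The next fact is standard (cf.\ \cite{Rhe,Se2}).

\begin{la}\label{abelian}
If $Y$ is an abelian normal subgroup of $\Gamma=\langle y_1,\ldots,y_d\rangle$,
then each element of $[Y,\Gamma]$ has the form $[a_1,y_1]\cdots[a_d,y_d]$ with
$a_i\in Y$.
\end{la}
\begin{proof}
The elements $y_i-1$ generate the augmentation ideal of $\Z\Gamma$ as a left
ideal. In additive notation, therefore, $[Y,\Gamma]=\sum_i Y(y_i-1)$.
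\end{proof}

\begin{numba}\label{setup}
Fix $d\in\N$, and let $F$ be free of rank $d$. Throughout the article,
\[
G:=F/[F''',F]=\langle x_1,\ldots,x_d\rangle,\qquad
H:=G',\qquad N:=G'',\qquad Z:=G''',
\]
where the $x_i$ are the images of a basis. Then $Z$ is central in $G$. We put
\[
Q:=G/N,\qquad A:=H/N,\qquad M:=N/Z.
\]
The groups $M$ and $Z$ are written additively, and $M$ is a $\Z Q$-module.
Commutators define an alternating, biadditive, $Q$-invariant map
$\langle\cdot,\cdot\rangle\colon M\times M\to Z$ whose values generate $Z$.
We have
\begin{equation}\label{adjoint}
\langle m\alpha,m'\rangle=\langle m,m'\wb{\alpha}\rangle
\quad\mbox{for all $\alpha\in\Z Q$.}
\end{equation}
Let $\Pi$ be the set of all products $[g_1,x_1]\cdots[g_d,x_d]$ with $g_i\in G$.

For $q\in Q$, let $|q|$ be the maximum norm of its image in $Q/A\cong\Z^d$.
Let $I$ be the augmentation ideal of $\Z A$. For $\ell\in\N$, let $I_\ell$ be the
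ideal of $\Z A$ generated by the elements
\[
[x_i,x_j]^q-1\qquad (1\leq i,j\leq d,\;\; |q|\leq\ell).
\]
There are finitely many of these, since $A$ is abelian. Moreover,
\begin{equation}\label{ideals}
I=\bigcup_\ell I_\ell,\qquad \wb{I_\ell}=I_\ell,\qquad
qI_\ell q^{-1}\sub I_{\ell+|q|}.
\end{equation}
\end{numba}

\begin{la}\label{quadratic}
Given $r_1,\ldots,r_t\in M$, there exist $\mu_{ij}\in\Z Q$ such that
\[
f(s):=\sum_{j=1}^t\langle s_j,r_j\rangle
+\sum_{i,j=1}^t\langle s_i\mu_{ij},s_j\rangle\;\in\;\Pi
\]
for all $s=(s_1,\ldots,s_t)\in M^t$.
\end{la}
\begin{proof}
Lift the $r_j$ and $s_j$ to $N$, and fix a word in the $x_i^{\pm1}$ for each
$r_j$. Telescoping along this word expresses $[s_j,r_j]=s_j^{-1}s_j^{r_j}$ as a
product of factors $[s_j^g,x_i]^{\pm1}$, where the elements $g$, the indices $i$
and the signs depend only on the word. For $a,b\in N$ and $x\in G$, we have
\[
ab=ba[a,b],\qquad [a,x]^{-1}=[a^{-1},x]\,[[a^{-1},x],a],
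\]
\[
[a,x][b,x]=[ab,x]\,[[a,x],b]^{-1},
\]
by (\ref{commid}) and because $N'$ is central. A sequence of these
substitutions, chosen independently of $s$, transforms $\prod_j[s_j,r_j]$ into
an element of $\Pi$ times a product of central factors. Each of those factors
is $\langle m,m'\rangle$ for fixed $\Z Q$-linear combinations $m,m'$ of
$s_1,\ldots,s_t$. The assertion now follows from (\ref{adjoint}).
\end{proof}

\begin{la}\label{firstred}
We have $2Z\sub\Pi\,\Pi^{-1}$ and $Z\sub\Pi\cdot\langle MI,M\rangle$,
where $\langle MI,M\rangle$ is the subgroup generated by the indicated values.
\end{la}
\begin{proof}
If $z=\sum_j\langle s_j,r_j\rangle$, then $2z=f(s)-f(-s)$ with $f$ as in
Lemma~\ref{quadratic}. For the second assertion, put $Y:=[N,H]$. Then $Y/Z=MI$,
and $Y$ is abelian modulo the central subgroup $[Y,N]=\langle MI,M\rangle$.
By the three subgroups lemma,
\[
Z=[[H,H],N]\leq[[N,H],H]\leq[Y,G].
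\]
Apply Lemma~\ref{abelian} in $G/[Y,N]$.
\end{proof}

\begin{numba}\label{crowell}
Put $C:=\F_2A$ and $\wb{M}:=M/2M$. Let $\Delta(H)$ and $\Delta(N)$ be the
augmentation ideals of $\F_2H$ and $\F_2N$. Right multiplication makes
\[
D:=\Delta(H)/\Delta(H)\Delta(N)
\]
a $C$-module. Write $\delta(h)\in D$ for the class of $h-1$, and
$\partial\colon D\to C$ for the natural map. We use the well-known fact that
$\delta$ induces an isomorphism of $C$-modules from $\wb{M}$ onto $\ker\partial$
(reduce the $\Z$-split exact sequence of \cite[Theorem VI.6.3]{HS} modulo $2$).
We identify $\wb{M}$ with $\ker\partial$.

The group $G$ acts on $C$ and $D$ by conjugation, compatibly with the module
structure, with $\delta$ and with $\partial$. Left multiplication on $D$ is given
by $(h-1)\theta=\delta(h)\,\partial\theta$. Hence, for $h,h'\in H$ and
$\theta\in D$,
\begin{equation}\label{deriv}
\delta(hh')=\delta(h)h'+\delta(h'),\quad
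\delta(h^{-1})=\delta(h)h^{-1},\quad
\theta^h=\theta h+\delta(h)\,\partial\theta .
\end{equation}
We define an alternating $C$-bilinear map $D\times D\to\wb{M}$ by
\begin{equation}\label{diamond}
\theta\diamond\theta':=\theta\,\partial\theta'+\theta'\,\partial\theta .
\end{equation}
Since $[h,h']-1=h^{-1}h'^{-1}(hh'-h'h)$ and left multiplication by $H$ is
trivial on $\ker\partial$, we have
$\delta([h,h'])=\delta(h)\diamond\delta(h')$.
Thus the values of $\diamond$ span $\wb{M}$.
\end{numba}

\section{Results on shift-invariant relations}

This section contains two propositions which do not involve $G$.
The first provides convolutional codes of fixed rate in which the supports of
code words must meet. If $\ph\colon\Z\to\F_2$ has finite support and
$y=(y_j)_{j\in\Z}$ is a sequence in an $\F_2$-vector space, we write
\[
(\ph y)_r:=\sum_{l}\ph(l)\,y_{r+l}.
\]
We set $K:=500$.

\begin{prop}\label{code}
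For each $n\in\N$, there are $\ph_1,\ldots,\ph_K\colon\Z\to\F_2$, supported in
$\{-2n,\ldots,2n\}$, with the following property. Let $y$ and $y'$ be sequences in
$\F_2$-vector spaces, neither of which vanishes identically on
$\{-n,\ldots,n\}$. Then
\[
(\ph_ay)_r\neq0\quad\mbox{and}\quad(\ph_by')_r\neq0
\]
for some $a,b\in\{1,\ldots,K\}$ and some $r$ with $|r|\leq n$.
\end{prop}

For the second proposition, let $B:=\F_2[u_j\colon j\in\Z]$ be a polynomial ring
and $E$ the free $B$-module with basis $(e_j)_{j\in\Z}$. Let
$\partial\colon E\to B$ be the linear map with $\partial e_j=u_j$, and define
$\diamond$ on $E$ by (\ref{diamond}). The elements $e_i\diamond e_j$ are the
Koszul relations. The \emph{shift} $\sigma$ acts on $B$ and $E$ by
$u_j\mapsto u_{j+1}$, $e_j\mapsto e_{j+1}$.

\begin{prop}\label{onedim}
For each $n\in\N$, there are $K^2+6$ elements of $\ker\partial\sub E$ such that
the $B$-submodule $R$ generated by their images under all $\sigma^i$, $i\in\Z$,
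satisfies
\[
u_0^k\,e_j\in Be_0+R\qquad(|j|\leq n)
\]
for some $k\in\N$.
\end{prop}

The point is that the number of elements does not depend on $n$.
We begin with the codes, which are obtained by a random choice in the manner
of Gilbert and Varshamov.\medskip

\noindent{\bf Proof of Proposition~\ref{code}.}
Call $r$ a \emph{zero} for $y$ if $(\ph_ay)_r=0$ for all $a$. It suffices to
arrange that a sequence which does not vanish identically on $\{-n,\ldots,n\}$
has at most $n$ zeros among these $2n+1$ integers. After applying a linear
functional, we need only consider sequences in $\F_2$.

The vectors $y[r]:=(y_{r+l})_{|l|\leq2n}$ are called the \emph{rows} of $y$.
A non-zero sequence $z$ has \emph{complexity} $\rho$ if its translates span a
space of finite dimension $\rho$. In this case, the minimal polynomial of the
shift on that space has degree $\rho$ and non-zero constant term. Hence any
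$\rho$ consecutive translates form a basis, and an element of the space which
vanishes at $\rho$ consecutive places is zero. In particular, there are at most
$4^\rho$ sequences of complexity $\rho$, and any $\rho$ consecutive rows of such
a sequence are linearly independent if $\rho\leq 4n+1$.

Choose $\ph_1,\ldots,\ph_K$ independently and uniformly with the prescribed
support. Given $m$ linearly independent rows, the probability that at least
$m/10$ of their indices are zeros is at most $2^m2^{-Km/10}=2^{-49m}$.
Put $m:=\lceil n/10\rceil$. A block of $m$ consecutive rows depends on
$4n+m\leq41m$ entries of the sequence. Since
\[
2^{41m}2^{-49m}+\sum_{\rho\geq1}4^\rho2^{-49\rho}<1,
\]
we can choose the $\ph_a$ such that the following hold. (By translation
invariance, each condition need only be imposed at one position.)
\begin{itemize}
\item[(a)] For every sequence, fewer than $m/10$ of the indices of any $m$
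consecutive, linearly independent rows are zeros.
\item[(b)] For a sequence of complexity $\rho\leq m$, fewer than $\rho/10$ of any
$\rho$ consecutive integers are zeros.
\end{itemize}

Suppose that $y$ does not vanish identically on $\{-n,\ldots,n\}$. We claim that
this set is a disjoint union of at most three intervals, on each of which the
rows of $y$ are either linearly independent or equal to those of a sequence of
complexity at most $2n$.

This is clear if all $2n+1$ rows are independent. Otherwise, there is a relation
$\sum_{i=0}^kc_i\,y[r_0+i]=0$ among them with $c_0=c_k=1$. Here $k\geq1$, since
none of these rows vanishes. On $\{r_0-2n,\ldots,r_0+k+2n\}$, the sequence $y$
agrees with a solution $z$ of the corresponding recurrence on $\Z$. Then
$z\neq0$, and $z$ has complexity at most $2n$. Let $J\sub\{-n,\ldots,n\}$ be the
largest interval containing $r_0$ on which $y[r]=z[r]$, and let $r_1:=\max J$.
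If $r_1<n$, then $y-z$ vanishes on $\{r_1-2n,\ldots,r_1+2n\}$ and has the value
$1$ at $r_1+2n+1$. Suppose that
\[
\sum_{r_1<r\leq r_2}c'_r\,y[r]=0\quad\mbox{with $r_2\leq n$ and $c'_{r_2}=1$.}
\]
Then $\sum_rc'_rz_{r+l}=0$ for $-2n\leq l\leq2n+r_1-r_2$. These are more than
$2n$ consecutive values of $l$, so the equation holds for all $l\in\Z$.
Taking $l=2n+1+r_1-r_2$, we get $0=\sum_rc'_r(y-z)_{r+l}=1$, which is absurd.
Hence the rows to the right of $J$ are independent. By symmetry, so are those
to the left. This proves the claim.

Cut each interval into blocks of length $\rho$ if its rows come from a sequence
of complexity $\rho\leq m$, and into blocks of length $m$ otherwise. Condition
(a) or (b) applies to each block, and at most $m-1$ indices per interval are
left over. So $y$ has at most
\[
\frac{2n+1}{10}+3(m-1)<\frac{5n+1}{10}\leq n
\]
zeros in $\{-n,\ldots,n\}$.\done

Three lemmas prepare the proof of Proposition~\ref{onedim}; in them,
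$n\in\N$ is fixed. The first concerns the equations
\begin{equation}\label{anti}
\sum_{j\,:\;0<|2j-s|\leq n}u_{s-j}\,w_j=0\qquad(s\in\Z).
\end{equation}
They are truncations of the sums $\sum_{i+j=s}p_{ij}$ of Pl\"ucker coordinates,
which form a classical system of parameters for a Grassmannian of planes
(cf.\ \cite{DEP}).

\begin{la}\label{propagate}
Let $O$ be a commutative local ring and $V$ an $O$-module. Let $u_j\in O$ and
$w_j\in V$ satisfy {\rm(\ref{anti})}, and put $V(m):=\sum_{|j-m|\leq n}Ow_j$.
If $u_m$ and $u_{m'}$ are units and $|m-m'|\leq n$, then $V(m)=V(m')$.
\end{la}
\begin{proof}
The equations are invariant under reflection of the indices. So it suffices to
show that $V(m')\sub V(m)$ if $m<m'$. Let $W$ be the tensor product of
$(V(m)+V(m'))/V(m)$ with the residue field. By Nakayama's lemma, we must show that
$W=0$. If not, take the least $j$ with $m+n<j\leq m'+n$ such that $w_j\neq0$
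in $W$. Let $i$ be the least index $\geq j-n$ for which $u_i$ is a unit.
Then $i\leq m'<j$.

Consider (\ref{anti}) for $s=i+j$. For each of its terms $u_{i'}w_{j'}$, both
$i'$ and $j'$ lie in $\{j-n,\ldots,m'+n\}$. If $j'<j$, then $w_{j'}=0$ in $W$.
If $j'>j$, then $i'<i$, so $u_{i'}$ is not a unit. Only the term $u_iw_j$
remains, and hence $w_j=0$ in $W$, a contradiction.
\end{proof}

The second lemma is a minimum principle.

\begin{la}\label{minimum}
Let $v_j\in[0,\infty]$ for $j\in\Z$. Suppose that, whenever $v_m<\infty$, there
are $i_1,\ldots,i_{2n}\in\{-n,\ldots,n\}$, not all zero, such that
\[
\sum_l i_l=0\quad\mbox{and}\quad\sum_l v_{m+i_l}\leq2n\,v_m .
\]
Then $\min_{j\in J}v_j=\inf_{j\in\Z}v_j$ for every set $J$ of $n$ consecutive
integers.
\end{la}
\begin{proof}
Suppose that $v_c<\min_{j\in J}v_j$; by symmetry, let $c>\max J$. For small
$\ve>0$, the numbers $h_j:=v_j+\ve j$ still satisfy $h_c<\min_{j\in J}h_j$.
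As $h_j\to\infty$ for $j\to\infty$, they have a minimum on $\{j\geq\min J\}$,
and there is a largest index $m$ at which it is attained. Then $m>\max J$, so
$m-n\geq\min J$. Hence $h_{m+i_l}\geq h_m$ for all $l$, with strict inequality
for the positive $i_l$. Summing over $l$ contradicts the hypothesis.
\end{proof}

The third lemma uses rapidly growing exponents to prevent cancellation.

\begin{la}\label{lacunary}
Let $\K$ be a field of characteristic $2$ with a real-valued valuation $v$.
Let $u_j,w_j\in\K$, where $v(u_j)\geq1$ for all $j$ and the $v(w_j)$ are bounded
below. Suppose that, for all $i\in\Z$ and both signs,
\begin{equation}\label{lac}
\sum_{l=1}^n u_i^{10^l-1}\,u_{i\pm l}^{2\cdot10^l-1}\,
(u_{i\pm l}w_i+u_iw_{i\pm l})=0 .
\end{equation}
Then $w_i/u_i=w_j/u_j$ whenever $u_iu_j\neq0$ and $|i-j|\leq n$.
\end{la}
\begin{proof}
Terms of (\ref{lac}) with $u_iu_{i\pm l}=0$ vanish, so we only consider indices
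$j$ with $u_j\neq0$. Put $v_j:=v(u_j)$ and $\lambda_j:=w_j/u_j$.
For $0<|i-j|\leq n$, the term belonging to $j=i\pm l$ has the valuation
\[
y(i,j):=v(\lambda_i-\lambda_j)+c(i,j),\quad\mbox{where}\quad
c(i,j):=10^{|i-j|}(v_i+2v_j).
\]
These valuations are bounded below. Let $y_*$ be their infimum; we must show that
$y_*=\infty$.

Otherwise, some term has valuation $<y_*+1$. As the sum containing it is zero,
so does a second term of that sum. We thus have $y(i,j),y(i,j')<y_*+1$ for
indices with $j$ strictly between $i$ and $j'$. From
\[
10^{|i-j|}(v_j-v_i)=y(i,j)-y(j,i)<1
\]
we get $v_j\leq2v_i$. Put $l:=|i-j'|$. Then both $c(i,j)$ and $c(j,j')$ are at
most $10^{l-1}(5v_i+2v_{j'})$, and hence at most
\[
10^l(v_i+2v_{j'})-1=c(i,j')-1 .
\]
The ultrametric inequality for $\lambda_i-\lambda_{j'}$ now gives
\[
y(i,j')\geq\min\{y(i,j),y(j,j')\}+1\geq y_*+1,
\]
a contradiction.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{onedim}.}
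Take $\ph_1,\ldots,\ph_K$ as in Proposition~\ref{code}. Let $R_0\sub\ker\partial$
be generated by the shifts of the following $K^2+4$ elements:
\begin{align}
&\sum_{i+j=s,\;0<j-i\leq n}e_i\diamond e_j &&(s=0,1),\label{gen1}\\
&\sum_{l=1}^n u_0^{10^l-1}u_{\pm l}^{2\cdot10^l-1}\,(e_0\diamond e_{\pm l})
&&\mbox{(both signs),}\label{gen2}\\
&\Big(\sum_l\ph_a(l)\,u_le_l\Big)\diamond\Big(\sum_l\ph_b(l)\,e_l\Big)
&&(1\leq a,b\leq K).\label{gen3}
\end{align}
Put $V:=E/R_0$; the map $\partial$ factors through $V$. Let $\wb{e}_j\in V$ be the
image of $e_j$, and $V(m):=\sum_{|j-m|\leq n}B\wb{e}_j$. By (\ref{gen1}), the
$\wb{e}_j$ satisfy (\ref{anti}). We say that $m\in\Z$ is \emph{bad} at a prime
ideal $\cp$ of $B$ if
\[
u_m\notin\cp\quad\mbox{and}\quad(V(m)/B\wb{e}_m)_\cp\neq0 .
\]
Then $m$ is also bad at each prime $\cq\supseteq\cp$ with $u_m\notin\cq$.

\emph{Step} 1: \emph{a determinant.}
The equations (\ref{anti}) with $0<|s|\leq n$ only involve indices $j$ with
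$|j|\leq n$. Modulo $B\wb{e}_0$, they are $2n$ linear relations among the $2n$
generators $\wb{e}_j$, $0<|j|\leq n$. Their determinant $\Delta_0\in B$ therefore
annihilates $V(0)/B\wb{e}_0$. The $(s,j)$-entry of the matrix is $u_{s-j}$ or $0$,
and each diagonal entry is $u_0$. Hence $\Delta_m:=\sigma^m\Delta_0$ is the sum of
$u_m^{2n}$ and certain monomials
\begin{equation}\label{monom}
u_{m+i_1}\cdots u_{m+i_{2n}}\quad
\mbox{with $|i_l|\leq n$, $\;\sum_l i_l=0$, not all $i_l=0$.}
\end{equation}
If $m$ is bad at $\cp$, then $\Delta_m\in\cp$.

\emph{Step} 2: \emph{if some $m$ is bad at $\cp$, then
$S:=\{j\colon u_j\notin\cp\}$ meets every set of $n$ consecutive integers, each
element of $S$ is bad at $\cp$, and $V_\cp=V(m)_\cp$.}

Let $m'\in S$ with $|m-m'|\leq n$. Then $V(m)_\cp=V(m')_\cp$ by
Lemma~\ref{propagate}. If this module were generated by $\wb{e}_{m'}$, we would
have $\wb{e}_m=c\,\wb{e}_{m'}$, and applying $\partial$ would show that $c$ is a
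unit. This contradicts the badness of $m$. So $m'$ is bad. Next, since
$\Delta_m\in\cp$, one of the monomials (\ref{monom}) is not in $\cp$. Thus $S$
contains points on both sides of $m$ within distance $n$. Repeating these two
observations proves the assertion.

\emph{Step} 3: \emph{$0$ is not bad at any prime $\cp$ contained in the maximal
ideal $\cm:=(u_j\colon j\in\Z)$.}

Suppose that it is. Choose a valuation ring $O_1$ dominating the local domain
$(B/\cp)_\cm$, and $m\in\{1,\ldots,n\}$ such that $u_m$ divides all of
$u_1,\ldots,u_n$ in $O_1$. Then $u_m$ is a non-unit of $O_1$, and it is non-zero by
Step~2. The ideals $\bigcap_ku_m^kO_1\subset\sqrt{u_mO_1}$ are adjacent primes.
Factoring out the first and localizing at the second, we obtain a valuation ring
$O$ of rank one. Let $\K$ be its field of fractions, and let $v$ be the
real-valued valuation with $v(u_m)=1$. The kernel $\cq$ of $B\to O$ contains $\cp$
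but not $u_m$. So $m$ is bad at $\cq$.

For the rest of this step, we regard the $u_j$ as elements of $O$ and put
$S:=\{j\colon u_j\neq0\}$. By Steps 1 and 2, $\Delta_j=0$ in $O$ for all $j\in S$.
In view of (\ref{monom}), Lemma~\ref{minimum} applies to the numbers $v(u_j)$.
Their minimum on $\{1,\ldots,n\}$ is $1$. Hence $v(u_j)\geq1$ for all $j$, with
equality at least once among any $n$ consecutive indices.

By Step~2, $(V/B\wb{e}_m)_\cq$ is non-zero and finitely generated. It therefore
maps onto the residue field of $\cq$, which is contained in $\K$. We obtain a
non-zero $B$-linear map $V\to\K$, $\wb{e}_j\mapsto w_j$, with $w_m=0$.
Apply Lemma~\ref{propagate} to the elements $u_j/u_m\in O$ and $w_j\in\K$.
It shows that all $w_j$ lie in $\sum_{|j-m|\leq n}Ow_j$. So the $v(w_j)$ are
bounded below. By (\ref{gen2}) and Lemma~\ref{lacunary}, the ratio $w_j/u_j$ is
constant on $S$, and hence zero. Thus $u_jw_j=0$ for all $j\in\Z$.

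With $y_j:=u_j^2$, the shifts of (\ref{gen3}) now yield
\[
(\ph_ay)_r\,(\ph_bw)_r=0\quad\mbox{for all $a$, $b$ and $r$.}
\]
By Proposition~\ref{code}, applied to translates of $y$ and $w$, the sequence $w$
vanishes within distance $n$ of each point of $S$. Hence $w=0$, a contradiction.

\emph{Step} 4: \emph{the remaining primes.}
The annihilator of the finitely generated module $V(0)/B\wb{e}_0$ meets the
multiplicative set $\{u_0^k\beta\colon k\geq0,\;\beta\in1+\cm\}$. Otherwise, a
prime containing the annihilator and disjoint from this set would contradict
Step~3. Let $u_0^k\beta$ lie in the intersection. Then
\[
1+\prod_{|i|\leq n}\sigma^i\beta\in\cm ,
\]
so this element equals $\partial\zeta$ for some $\zeta\in E$. Put
$\zeta_j:=\sigma^j\zeta$. Let $R$ be generated by $R_0$ and the shifts of the two
elements $\zeta_0\diamond\zeta_1$ and $\zeta_0\diamond e_0$.

Let $\cp$ be any prime with $u_0\notin\cp$. We claim that
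$e_j\in(Be_0+R)_\cp$ for $|j|\leq n$. This is clear if $\beta\notin\cp$.
If $\beta\in\cp$, then $\partial\zeta_j\in1+\cp$ for $|j|\leq n$. The new relations
show that these $\zeta_j$ all generate the same submodule of $(E/R)_\cp$, that
this submodule contains the $e_j$, and that it is also generated by $e_0$.
This proves the claim. So each prime containing the annihilator of $e_j$ in
$E/(Be_0+R)$ contains $u_0$, and the annihilator contains a power of $u_0$.\done

\section{Submodules with boundedly many generators}

We return to the notation of Section~\ref{secbasic}. Our aim is:

\begin{prop}\label{generation}
There is $b(d)\in\N$ with the following property. For all
$r_1,\ldots,r_t\in M$ and $\ell\in\N$, there are $k\in\N$ and a $\Z Q$-submodule
$M_1\sub M$ with $b(d)$ generators such that
\[
r_jI_\ell^{\,k}\sub M_1+2M\qquad(1\leq j\leq t).
\]
\end{prop}

\begin{defn}
Let $U\sub\wb{M}$ be a $G$-submodule and $\eta,\theta\in D$. We say that $U$
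\emph{ties $\theta$ to $\eta$} if $\theta(\partial\eta)^k\in\eta C+U$ for some
$k\in\N$.
\end{defn}

The elements tied to $\eta$ form a $C$-submodule of $D$. If $U$ ties $\theta$ to
$\eta$, it also ties $\theta^g$ to $\eta^g$ for all $g\in G$. For a prime ideal
$\cp$ of $C$, consider the $C$-submodule
\[
L_\cp(\eta):=\{\theta\in D\colon\theta c\in\eta C+U
\mbox{ for some }c\in C\setminus\cp\}.
\]
By considering the annihilator of $\theta$ modulo $\eta C+U$, we see that $U$ ties
$\theta$ to $\eta$ if and only if $\theta\in L_\cp(\eta)$ for all primes $\cp$ with
$\partial\eta\notin\cp$.

The following lemma extends Proposition~\ref{onedim} to several directions.
Put $G_i:=\langle x_1,\ldots,x_i\rangle$ and $G_0:=\{1\}$.

\begin{la}\label{tying}
For $0\leq i\leq d$ and $t\in\N$, there is $b_i(t)\in\N$ with the following
property. Let $\eta\in D$, let $\Theta\sub D$ have at most $t$ elements, and let
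$\Omega\sub G_i$ be finite. Then some $G$-submodule $U\sub\wb{M}$ with $b_i(t)$
generators ties $\theta^\omega$ to $\eta$ for all $\theta\in\Theta$ and
$\omega\in\Omega$.
\end{la}
\begin{proof}
For $i=0$, take the generators $\eta\diamond\theta$ with $\theta\in\Theta$.

\emph{Induction step.}
Put $\tau:=x_i$ and $\Sigma:=\{x_1^{\pm1},\ldots,x_{i-1}^{\pm1}\}$. Lengths in
$G_{i-1}$ refer to $\Sigma$. Adjoin to $\Theta$ the elements $\delta([s,\tau])$ for
$s\in\Sigma$. The subgroup $[G_{i-1},\langle\tau\rangle]$ is normal in $G_i$.
So each $\omega\in\Omega$ can be written as
\begin{equation}\label{normalform}
\omega=\tau^jgh,
\end{equation}
where $g\in G_{i-1}$ and $h$ is a product of elements $[g',\tau^r]^{\pm1}$ with
$g'\in G_{i-1}$. Choose $n$ larger than all $|j|$ and $|r|$, and than the lengths
of all $g$ and $g'$, which occur. With $\ph_1,\ldots,\ph_K$ as in
Proposition~\ref{code}, put
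\[
\theta_a:=\sum_l\ph_a(l)\,\theta^{\tau^l}\quad\mbox{for $\theta\in D$.}
\]

We take two sets of generators for $U$.
\begin{itemize}
\item[(i)] Map $B\to C$ and $E\to D$ by $u_j\mapsto\partial(\eta^{\tau^j})$ and
$e_j\mapsto\eta^{\tau^j}$. These maps respect $\partial$ and turn $\sigma$ into
conjugation by $\tau$. Proposition~\ref{onedim}, with $3n$ in place of $n$, gives
$K^2+6$ generators which tie $\eta^{\tau^j}$ to $\eta$ for $|j|\leq3n$. Hence they
tie $(\eta_a)^{\tau^r}$ to $\eta$ for all $a$ and $|r|\leq n$.
\item[(ii)] For each $a$, the induction hypothesis gives $b_{i-1}(K(t+2i))$
generators which tie $(\theta_b)^g$ to $\eta_a$ for all $\theta\in\Theta$, all $b$,
and all $g\in G_{i-1}$ of length at most $n$.
\end{itemize}
Thus $b_i(t):=K^2+6+K\,b_{i-1}(K(t+2i))$ generators are used.

Fix a prime $\cp$ with $\partial\eta\notin\cp$, and put $L:=L_\cp(\eta)$.
By (\ref{deriv}),
\[
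P:=\{h\in H\colon\delta(h)\in L\}
\]
is a subgroup of $H$, and $L^h=L$ for all $h\in P$. We prove, by induction on the
length of $g\in G_{i-1}$ up to length $n$, that
\begin{align}
[g,\tau^r]&\in P &&\mbox{for $|r|\leq n$,}\label{claim1}\\
\theta^{\tau^jg}&\in L &&\mbox{for $|j|\leq n$ and $\theta\in\Theta$.}
\label{claim2}
\end{align}
By (\ref{commid}), $[g,\tau^r]$ is a product of elements
$([s,\tau]^{\tau^jg'})^{\pm1}$ with $s\in\Sigma$, $|j|\leq n$ and $g'$ shorter
than $g$; for $g=1$ the product is empty. As $\delta([s,\tau])\in\Theta$, these
elements lie in $P$ by (\ref{claim2}) for $g'$. This gives (\ref{claim1}) for $g$.

Suppose that (\ref{claim2}) fails for $g$ and some $\theta$. Then
Proposition~\ref{code} applies to the sequences
\[
y_j:=\partial(\eta^{\tau^j})+\cp\in C/\cp\quad\mbox{and}\quad
y'_j:=\theta^{\tau^jg}+L\in D/L .
\]
It provides $a$, $b$ and $|r|\leq n$ such that $\zeta:=(\eta_a)^{\tau^r}$ satisfies
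$\partial\zeta\notin\cp$, while $(\theta_b)^{\tau^rg}\notin L$. We have
$\zeta\in L$ by (i), and $U$ ties $(\theta_b)^{g\tau^r}$ to $\zeta$ by (ii).
As $\partial\zeta\notin\cp$, it follows that $(\theta_b)^{g\tau^r}\in L$.
But $g\tau^r=\tau^rg\,[g,\tau^r]$, and $[g,\tau^r]\in P$. Hence
$(\theta_b)^{\tau^rg}\in L$, a contradiction.

Now (\ref{normalform}), (\ref{claim1}) and (\ref{claim2}) show that
$\theta^\omega\in L$ for all $\theta\in\Theta$ and $\omega\in\Omega$.
Since $\cp$ was arbitrary, $U$ ties these elements to $\eta$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{generation}.}
Let $\Theta:=\{\delta([x_i,x_j])\colon1\leq i,j\leq d\}$. By (\ref{deriv}), the
$G$-conjugates of $\Theta$ span $D$ over $C$. By \ref{crowell}, there is thus a
finite set $\Omega_0\sub G$ such that the images of $r_1,\ldots,r_t$ in $\wb{M}$ are
$C$-linear combinations of elements $\theta\diamond\theta'$ with
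$\theta,\theta'\in\Theta^{\Omega_0}$. There is also a finite set $\Omega_1\sub G$
such that $\partial(\Theta^{\Omega_1})$ generates the image of $I_\ell$ in $C$.

Apply Lemma~\ref{tying} with $i=d$ and $\Omega=\Omega_0\Omega_1^{-1}$ to each
$\eta\in\Theta$, and add the resulting submodules. We obtain $U\sub\wb{M}$ with
$b(d):=d^2\,b_d(d^2)$ generators. By conjugation, $U$ ties every element of
$\Theta^{\Omega_0}$ to every element of $\Theta^{\Omega_1}$.

If $\theta$ and $\theta'$ are both tied to $\eta$, then
$(\theta\diamond\theta')(\partial\eta)^k\in U$ for large $k$, since
$\eta\diamond\eta=0$ and $U\diamond D\sub U$. So, modulo $U$, each $r_j$ is
annihilated by a power of each of the finitely many generators of $I_\ell$, and
hence by a power of $I_\ell$. Let $M_1$ be generated by lifts of the generators
of $U$.\done

\section{Proofs for Theorems \ref{thmA} and \ref{thmB}}

It remains to carry out the successive approximation. The essential feature of
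the next proposition is that $\ell$ does not depend on $k$.

\begin{prop}\label{approx}
Let $z\in\langle MI,M\rangle$. There exist $r_1,\ldots,r_t\in M$ and $\ell\in\N$
such that, for every $k\in\N$,
\[
z\in\Pi^{4^d}\cdot\sum_{j=1}^t\langle r_jI_{3\ell}^{\,k},M\rangle .
\]
\end{prop}
\begin{proof}
Write $z=\sum_{i,j}\langle r_i\alpha_{ij},r_j\rangle$ with $r_1,\ldots,r_t\in M$ and
$\alpha_{ij}\in I$. Let $\mu_{ij}$ and $f$ be as in Lemma~\ref{quadratic}. Choose
$\ell$ such that all $\alpha_{ij}$ lie in $I_\ell$, and $|\nu|\leq\ell$ for all
$\nu$ in the supports of the $\mu_{ij}$.

Divide the cube of radius $2\ell$ in $\Z^d$ into $4^d$ cubes of side $\ell$.
This covers $\{q\in Q\colon|q|\leq2\ell\}$ by subsets $X_1,\ldots,X_{4^d}$ such that
\begin{equation}\label{doubling}
|q\nu q'^{-1}|\leq2\ell\quad
\mbox{whenever $q,q'\in X_a$ and $|\nu|\leq\ell$.}
\end{equation}
For $k\geq0$, let $S_{a,k}$ be the additive subgroup of $M$ generated by all
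$r_i\alpha q$ with $\alpha\in I_\ell I_{3\ell}^{\,k}$ and $q\in X_a$. Put
\[
Z_k:=\sum_{a}\sum_{j}\langle S_{a,k},r_j\rangle .
\]
Then $z\in Z_0$, and $Z_k\sub\sum_j\langle r_jI_{3\ell}^{\,k},M\rangle$ by
(\ref{adjoint}). We claim that
\begin{equation}\label{gain}
\langle S_{a,k}\,\nu,\,S_{a,0}\rangle\sub Z_{k+1}\quad\mbox{for $|\nu|\leq\ell$.}
\end{equation}
Indeed, let $\alpha\in I_\ell I_{3\ell}^{\,k}$, $\alpha'\in I_\ell$ and
$q,q'\in X_a$. With $h:=q\nu q'^{-1}$, we have
\[
\langle r_i\alpha q\nu,\;r_j\alpha'q'\rangle
=\langle r_i\,\alpha\,(h\wb{\alpha'}h^{-1})\,h,\;r_j\rangle .
\]
Here $|h|\leq2\ell$ by (\ref{doubling}), and so $h\wb{\alpha'}h^{-1}\in I_{3\ell}$
by (\ref{ideals}). This proves (\ref{gain}).

As the pairing is alternating and satisfies (\ref{adjoint}), we deduce from
(\ref{gain}) that
\begin{equation}\label{newton}
f(s+s')\equiv f(s)+\sum_j\langle s'_j,r_j\rangle\pmod{Z_{k+1}}
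\end{equation}
for all $s\in(S_{a,0})^t$ and $s'\in(S_{a,k})^t$.

We now show that, for each $k\geq0$, there are tuples $s^{(a)}\in(S_{a,0})^t$ with
\[
z-\sum_af(s^{(a)})\in Z_k .
\]
For $k=0$, take $s^{(a)}=0$. Given such tuples for $k$, write the difference as
$\sum_a\sum_j\langle s'^{(a)}_j,r_j\rangle$ with $s'^{(a)}\in(S_{a,k})^t$.
By (\ref{newton}), the tuples $s^{(a)}+s'^{(a)}$ serve for $k+1$.
Each $f(s^{(a)})$ lies in $\Pi$, so the proof is complete.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thmB}.}
We first bound $\cw(G)$. Let $z\in\langle MI,M\rangle$, and take
$r_1,\ldots,r_t$ and $\ell$ from Proposition~\ref{approx}. By
Proposition~\ref{generation}, there are $k$ and a submodule $M_1$ with generators
$m_1,\ldots,m_{b(d)}$ such that $r_jI_{3\ell}^{\,k}\sub M_1+2M$ for all $j$. Hence
\[
z\in\Pi^{4^d}\cdot\big(\langle M_1,M\rangle+2Z\big).
\]
By (\ref{adjoint}), each element of $\langle M_1,M\rangle$ has the form
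$\sum_i\langle m_i,m'_i\rangle$, and so is a product of $b(d)$ commutators.
With Lemma~\ref{firstred}, we see that each element of $Z$ is a product of
$(4^d+3)d+b(d)$ commutators. Applying \ref{rhem} to $G/Z$, we get
\[
\cw(G)\leq w_0(d):=w_3(d)+(4^d+3)d+b(d).
\]

Now let $\Gamma$ be as in the theorem. Put $N_i:=\gamma_i(\Gamma'')$ and
$Y_i:=[N_i,\Gamma]$. Then $\Gamma/Y_2$ is a quotient of $G$, so its commutator width
is at most $w_0(d)$. For $i\geq2$ we have
\[
[N_i,N_i]\leq N_{i+2}\leq Y_{i+1}.
\]
By Lemma~\ref{abelian}, each element of $Y_i$ is therefore a product of $d$
commutators modulo $Y_{i+1}$. Since $N_c$ is abelian, each element of $Y_c$ is
itself a product of $d$ commutators. Using this for $i=2,\ldots,c$, we obtain
$\cw(\Gamma)\leq w_0(d)+(c-1)d$.

If $\Gamma$ is abelian-by-nilpotent-by-metabelian, then $\Gamma''$ is
abelian-by-nilpotent, so $\gamma_c(\Gamma'')$ is abelian for some $c\geq2$.\done

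\noindent{\bf Proof of Theorem~\ref{thmA}.}
Here $\gamma_2(\Gamma'')=\Gamma'''$ is abelian. By Theorem~\ref{thmB}, we can take
$w(d):=w_0(d)+d$.\done

\noindent{\bf Proof of Corollary~\ref{corC}.}
Write $\Gamma=F/R$, with $F'''\leq R$. Then $F/[R,F]$ has derived length at most
four. By Hopf's formula, $H_2(\Gamma,\Z)\cong(R\cap F')/[R,F]$. By
Theorem~\ref{thmA}, each class is represented by a product
$\prod_{i=1}^{w(d)}[a_i,b_i]\in R$ with $a_i,b_i\in F$. The images of the $a_i$ and
$b_i$ define a homomorphism to $\Gamma$ from the fundamental group of the closed
oriented surface of genus $w(d)$. By naturality of Hopf's formula, it takes the
fundamental class to the given class.\done

\begin{rem}\label{limits}
For greater derived length, $Q/A$ would be a non-abelian free soluble group.
We have used its commutativity in two essential places: in the induction of
Lemma~\ref{tying}, and in the covering (\ref{doubling}) by a number of sets
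independent of $\ell$. No such covering exists for word metrics on groups of
exponential growth, so a further idea is needed there.
\end{rem}

\begin{thebibliography}{99}
\bibitem{DEP} C. De Concini, D. Eisenbud and C. Procesi, \emph{Hodge Algebras},
Ast\'erisque {\bf 91}, Soc. Math. France, 1982.
\bibitem{For} O. Forster, \emph{\"Uber die Anzahl der Erzeugenden eines Ideals in
einem Noetherschen Ring}, Math. Z. {\bf 84} (1964), 80--87.
\bibitem{HS} P.\,J. Hilton and U. Stammbach, \emph{A Course in Homological
Algebra}, 2nd ed., Springer, 1997.
\bibitem{Kou} E.\,I. Khukhro and V.\,D. Mazurov (eds.), \emph{Unsolved Problems in
Group Theory. The Kourovka Notebook}, arXiv:1401.0300.
\bibitem{Nik} N. Nikolov, \emph{Algebraic properties of profinite groups},
arXiv:1108.5130.
\bibitem{NS} N. Nikolov and D. Segal, \emph{On finitely generated profinite
groups, I: strong completeness and uniform bounds}, Ann. of Math. {\bf 165}
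(2007), 171--238.
\bibitem{Rhe} A.\,H. Rhemtulla, \emph{Commutators of certain finitely generated
soluble groups}, Canad. J. Math. {\bf 21} (1969), 1160--1164.
\bibitem{Rom} V.\,A. Roman'kov, \emph{Width of verbal subgroups in solvable
groups}, Algebra and Logic {\bf 21} (1982), 41--49.
\bibitem{Se1} D. Segal, \emph{Closed subgroups of profinite groups},
Proc. London Math. Soc. {\bf 81} (2000), 29--54.
\bibitem{Se2} D. Segal, \emph{Words: Notes on Verbal Width in Groups},
London Math. Soc. Lecture Note Series {\bf 361}, Cambridge Univ. Press, 2009.
\bibitem{Str} P.\,W. Stroud, \emph{Topics in the Theory of Verbal Subgroups},
Ph.D. thesis, University of Cambridge, 1966.
\bibitem{Swa} R.\,G. Swan, \emph{The number of generators of a module},
Math. Z. {\bf 102} (1967), 318--322.
\end{thebibliography}
\end{document}
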